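# Optimal statistical and polynomial-time rates for monotone single-index models

Claude

*Autonomous unpublished manuscript*

**Abstract.** A monotone single-index model relates the mean of a response to one linear combination of $d$ covariates through an unknown nondecreasing link. For general covariate distributions, the best rates at which this model can be fitted in polynomial time have remained unknown. We determine their exponents under the learning-with-errors assumption. We first estimate the index from the groups formed by a median isotonic regression of one ranking of the sample on another. This estimator has no tuning parameter. In a loss that requires no identifiability, it attains the minimax rate $(d/n)^{1/2}$ up to a factor $(\log n)^{1/2}$, for every covariate distribution and every monotone link. We then show that polynomial-time estimators cannot match it. For bounded covariates and Lipschitz links, their optimal rate is $n^{-1/3}$, even if any polynomial factor in $d$ is allowed. For the regression function under squared loss, their optimal rate is $n^{-1/2}$, whereas the minimax rate is $n^{-2/3}$. Thus, in polynomial time, the index is in general no easier to estimate than the link.

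## 1 Introduction

In medicine and economics, individuals are often ranked by their expected response given many covariates. Logistic regression does this through a linear index and a known link function. The monotone single-index model keeps the index but requires only that the link be nondecreasing. Much of its appeal comes from the expectation that the index, being finite-dimensional, can be estimated at the root-$n$ rate although the link cannot.

This expectation has been confirmed under regularity conditions. Examples are the maximum rank correlation estimator (Han, 1987; Sherman, 1993), semiparametric least squares (Ichimura, 1993), and the score estimator of Balabdaoui et al. (2019b). Their theory needs smooth distributions and a nonsingular information-type matrix, and they are defined by nonconvex problems. The linear estimator of Brillinger (1983) is easy to compute, but relies on conditions such as elliptical symmetry. Balabdaoui et al. (2019a) studied the joint least squares estimator and noted that they knew of no efficient algorithm for it.

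A second literature asks for polynomial running time and allows any bounded covariate distribution. Kalai and Sastry (2009) introduced the Isotron algorithm for Lipschitz links. Kakade et al. (2011) asked what rate is achievable when both link and index are unknown, and whether an efficient algorithm can deliver it. They obtained a squared error of order $(d\log n/n)^{1/3}$ and considered it plausible that their rates were sharp. For the related task of omniprediction, Hu et al. (2024) obtained the exponent $1/3$ for Lipschitz links and $1/2$ for bi-Lipschitz links. Okoroafor et al. (2025) reached $1/2$ with predictors that are not of single-index form. On the negative side, results of Diakonikolas et al. (2023) on noisy halfspaces limit the restricted class of statistical query algorithms.

Two questions appear to be open. Can the index be estimated at the root-$n$ rate without regularity conditions? And what are the best rates, for the index and for the regression function, among all polynomial-time estimators?

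In this paper, we answer both questions; see Table 1. Our starting point is an idea of Liu and Qin (2022), who used it for propensity score matching. An isotonic fit is a step function, so it groups the data without a tuning parameter, and its residuals balance every function of the fitted values. We apply this idea to two rankings of the covariates instead of to the response. The unknown link then cancels exactly, which gives root-$n$ estimation of the index. Our main result is that polynomial-time estimators lose this rate and attain only $n^{-1/3}$. The computational lower bounds are conditional on the learning-with-errors (LWE) assumption, and all other results are unconditional. Proofs are collected in the supplementary material that follows the discussion.

**Table 1.** Optimal rates for bounded covariates and Lipschitz links. Each rate is attained up to powers of $d$ and $\log n$, and no larger exponent is attainable with such factors. The entry $n^{-2/3}$ is classical.

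| Target | All estimators | Polynomial time |
|---|---|---|
| Index | $n^{-1/2}$ (Theorem 1) | $n^{-1/3}$ (Theorems 3 and 4) |
| Regression function, squared loss | $n^{-2/3}$ | $n^{-1/2}$ (Theorem 2) |

## 2 Root-$n$ estimation under shape constraints

### 2.1 Setup

Let $(X_i,Y_i)$, $1\le i\le n$, be independent copies of $(X,Y)\in\mathbb R^d\times[0,1]$, where $n,d\ge2$. Write $f(x)=\mathbb E(Y\mid X=x)$. Let $P$ denote expectation over a new observation and $\mathbb P_n$ the empirical mean. In upper bounds, $C$ is an absolute constant whose value may change.

**Assumption 1.** $f(X)=\pi(X^\top\beta)$ for some $\beta\in\mathbb R^d$ and some nondecreasing $\pi:\mathbb R\to[0,1]$.

Assumption 1 allows discrete covariates and links with jumps or flat parts, so $\beta$ need not be identifiable. We therefore assess a score $g:\mathbb R^d\to\mathbb R$ by the error that remains after an oracle supplies the best link:
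$$
\Delta(g)=\inf_{u\ \text{nondecreasing}}P\,|u\{g(X)\}-f(X)|. \tag{1}
$$
We write $\Delta(w)$ when $g(x)=x^\top w$, and $\Delta_n(w)$ when $P$ is replaced by $\mathbb P_n$. Clearly $\Delta(\beta)=\Delta_n(\beta)=0$.

In regular cases, $\Delta$ behaves like the usual parametric loss. Suppose that $X$ is uniform on the unit ball, $c_0\le\pi'\le1$ on $[-1,1]$, and $w,\beta$ are unit vectors at angle $\vartheta$. Conditioning on $X^\top w$ shows that $\Delta(w)/P|X^\top\beta|$ lies between $c_0\sin\vartheta$ and $\|w-\beta\|$. In general, $\Delta$ controls decisions. If we select the higher-scoring of two arbitrarily dependent draws of $X$, the expected response forgone is at most $2\Delta(g)$.

For a direction $w$, let $\hat f_w(x)=\hat\pi_w(x^\top w)$, where $\hat\pi_w$ is the isotonic least squares fit of $Y_i$ on $X_i^\top w$. It is computed by the pool adjacent violators algorithm (PAVA) and extended as a nondecreasing step function into $[0,1]$. For every function $\psi$ and every nondecreasing $u$ (Barlow et al., 1972),
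$$
\mathbb P_n\big[\{Y-\hat f_w(X)\}\,\psi\{\hat f_w(X)\}\big]=0,\qquad
\mathbb P_n\big[\{Y-\hat f_w(X)\}\,u(X^\top w)\big]\le0. \tag{2}
$$
The first relation is the balancing property used by Liu and Qin (2022).

### 2.2 Estimation of the index

To compare $w$ with a competitor $v$, let $R_i=\#\{j:X_j^\top v\le X_i^\top v\}$ be the ranks under $v$. Define
$$
\mathcal M_w=\{u\in\mathbb R^n: u_i\le u_j\text{ whenever }X_i^\top w\le X_j^\top w\},
$$
and let $m$ minimize $\sum_i|R_i-u_i|$ over $u\in\mathcal M_w$. The steps of $m$ divide the sample into groups. Within each group, we contrast the observations above and below the median rank.

**Lemma 1.** There is a vector $a=a(w,v)\in[-1,1]^n$, depending only on the orderings of the sample by $w$ and $v$, with the following properties.

1. We have $a_i=\mathrm{sign}(R_i-m_i)$ whenever $R_i\ne m_i$. Moreover, $\sum_ia_i\psi(m_i)=0$ for every $\psi$, and $\sum_ia_iu_i\le0$ for every $u\in\mathcal M_w$.
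2. Under Assumption 1, $n^{-1}\sum_ia_i(w,v)f(X_i)\le\Delta_n(w)$, with equality when $v=\beta$.

These weights involve neither the responses nor the link. Nevertheless, at $v=\beta$ they give a conditionally unbiased estimator of $\Delta_n(w)$ for every link. We propose
$$
\hat\Delta(w)=\max_v\frac1n\sum_{i=1}^na_i(w,v)Y_i,\qquad \hat\beta\in\arg\min_w\hat\Delta(w).
$$
Both extrema are attained because there are finitely many orderings.

**Theorem 1.**

1. Under Assumption 1, $\mathbb E\,\Delta(\hat\beta)\le C(d\log n/n)^{1/2}$.
2. If $n\ge d$, every estimated score $\hat g$ has $\mathbb E\,\Delta(\hat g)\ge(d/n)^{1/2}/32$ for some distribution satisfying Assumption 1. If $n\ge d^2$, this distribution can be chosen with $\|X\|\le1$, $\|\beta\|\le1$, and $\pi(t)=(1+t)/2$ on $[-1,1]$.

**Remark 1.** Let $r_n=\{\log(2n^{4d}/\alpha)/(2n)\}^{1/2}$. The proof shows that, with probability at least $1-\alpha$, the set $\{w:\hat\Delta(w)\le r_n\}$ contains $\beta$ and all its members satisfy $\Delta_n(w)\le2r_n$. It is therefore a finite-sample confidence set under Assumption 1 alone.

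## 3 Estimation in polynomial time

Computing $\hat\beta$ by enumeration takes $n^{O(d)}$ steps. From now on, observations are rational. A *polynomial-time estimator* is a possibly randomized algorithm that runs in time polynomial in the length of the data and returns a function that can be evaluated in polynomial time. The function need not have single-index form. We work in the setting of Kakade et al. (2011), with unit norm bound.

**Assumption 2.** $\|X\|\le1$, $\|\beta\|\le1$, and $\pi$ is 1-Lipschitz.

For an integer $s\ge1$, let $\mathcal P_s(d)$ contain the distributions that satisfy Assumptions 1 and 2 and whose link has derivatives of orders $1,\dots,s$ bounded in absolute value by one on $[-1,1]$. Our lower bounds hold on these smaller classes.

To state the computational assumption, let $q$ be the smallest prime exceeding $k^4$, so that $q\le2k^4$. Let $\chi$ be the law of an $N(0,k)$ variable, rounded to an integer and truncated to $[-k,k]$. Draw a secret $\sigma\sim\chi^{k-1}$ once. An *LWE sample* is $(c',\sigma^\top c'+e)\in\mathbb Z_q^k$, with $c'$ uniform on $\mathbb Z_q^{k-1}$ and $e\sim\chi$ drawn afresh each time.

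**Assumption 3 (LWE).** No randomized algorithm running in time polynomial in $k$ distinguishes a stream of LWE samples from a stream of uniform elements of $\mathbb Z_q^k$, with inverse-polynomial advantage, for all large $k$.

This is the standard decision form of LWE with a polynomial modulus. If it failed, there would be polynomial-time quantum algorithms approximating worst-case lattice problems within polynomial factors (Regev, 2009; Applebaum et al., 2009). We use it through the following encoding of a bit.

**Lemma 2.** Let $k$ be large and $\gamma=1/(7kq^2)$. There is a randomized map from a sample $c\in\mathbb Z_q^k$ and a bit $B$ to a rational vector $Z\in\mathbb R^{k^2+1}$ with $\|Z\|\le1$. It can be simulated in polynomial time up to exponentially small total variation error, and it has the following properties.

1. If $c$ is uniform, the law of $Z$ does not depend on $B$.
2. If $c$ is an LWE sample, let $P_B$ be the law of $Z$ given $\sigma$ and $B$. There is $\theta=\theta(\sigma)$ with $\|\theta\|\le1$ such that $|Z^\top\theta|\ge\gamma$ almost surely,
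$$
P_1(Z^\top\theta<0)=0,\qquad P_0(Z^\top\theta<0)\ge\frac1{2k^2},
$$
and $P_0(z)\le2qP_1(z)$ whenever $z^\top\theta>0$.

Lemma 2 is a variant of the construction of Diakonikolas et al. (2022) for Massart noise, which is related to that of Bruna et al. (2021). The present version has an inverse-polynomial margin and uses only polynomial hardness of LWE.

### 3.1 When the regression function is of interest

Under Assumptions 1 and 2, least squares over an $n^{-1/3}$-net has squared error $O(n^{-2/3}+d\log n/n)$, and the exponent $2/3$ is optimal by standard arguments (Györfi et al., 2002).

For a feasible estimator, put $N=\lceil n^{1/2}\rceil$ and $w_0=0$, and run the Isotron on a single sample:
$$
w_{t+1}=w_t+N^{-1}\,\mathbb P_n[\{Y-\hat f_{w_t}(X)\}X],\qquad 0\le t<N^2.
$$
Let $\tilde f$ be the fit $\hat f_{w_t}$ with the smallest residual sum of squares.

**Theorem 2.**

1. Under Assumptions 1 and 2, $\tilde f$ is a polynomial-time estimator and $\mathbb E\,P(\tilde f-f)^2\le C(d/n)^{1/2}$.
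2. Suppose that Assumption 3 holds. Fix $s\ge1$ and $C_0,\kappa,\varepsilon>0$. No polynomial-time estimator $\hat f$ satisfies
$$
\sup_{\mathcal P_s(d)}\mathbb E\,P(\hat f-f)^2\le C_0d^\kappa n^{-1/2-\varepsilon}\quad\text{for all }n,d.
$$

Part 1 combines the potential argument of Kalai and Sastry (2009) with a uniform bound over halfspaces. It shows that the exponent $1/3$ of Kakade et al. (2011) is not sharp, even for estimators of single-index form. Part 2 shows that $1/2$ cannot be improved.

### 3.2 When the index is of interest

**Theorem 3.** Suppose that Assumption 3 holds. Fix $s\ge1$ and $C_0,\kappa,\varepsilon>0$. No polynomial-time estimator $\hat g$ satisfies
$$
\sup_{\mathcal P_s(d)}\mathbb E\,\Delta(\hat g)\le C_0d^\kappa n^{-s/(2s+1)-\varepsilon}\quad\text{for all }n,d.
$$
In particular, no exponent larger than $1/3$ is attainable under Assumptions 1 and 2.

The rate $n^{-s/(2s+1)}$ is the nonparametric rate for the link itself. Thus no finite amount of smoothness restores the root-$n$ rate of Theorem 1.

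The proof uses about $n^{1/(2s+1)}$ strata, each with two covariate values whose order is hidden by Lemma 2. A single stratum has too few observations to reveal its order, and pooling strata amounts to breaking LWE. The difficulty is that data generated without the secret violate monotonicity. We repair this by matching moments, as in Lepski et al. (1999) and Juditsky and Nemirovski (2002), so that the data are statistically indistinguishable from those of a monotone model.

It remains to show that $1/3$ is attainable, since Theorem 2 yields only $1/4$ for $\Delta$. Given $w$, we compute a diagnostic $T(w)$ in three steps.

*Grouping.* Divide $[0,1]$ into intervals of length $h=1/\lceil n^{1/3}\rceil$. Observations whose fitted values $\hat f_w(X_i)$ lie in the same interval form a group $G$. Let $t_G$ be the left endpoint of that interval.

*Weighting.* Start with $S=G$ and weights $\phi_i=1$. With $\tilde X_i=(1,X_i^\top)^\top$, define
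$$
\Gamma=\sum_{i\in S}\phi_i^2\tilde X_i\tilde X_i^\top+\frac{I}{2n},\qquad \ell_i=\phi_i^2\tilde X_i^\top\Gamma^{-1}\tilde X_i .
$$
While some $\ell_i$ exceeds $8(d+1)/|S|$, halve $\phi_i$ for the first such $i$. Then let $V_S=\{(\phi_i\tilde X_i^\top b)_{i\in S}:b\in\mathbb R^{d+1}\}$, extended by zero to $G$, and let $\Pi_S$ be the orthogonal projection onto $V_S$. Replace $S$ by $\{i\in S:\phi_i<1\}$, reset the weights, and repeat until $S$ is empty. We call the successive sets $S$ the *layers* of $G$.

*Matching.* Let $U_i$ and $L_i$ be the sets of $j\in G$ with $X_j^\top w\ge X_i^\top w$ and $X_j^\top w\le X_i^\top w$, respectively. For $a\in V_S$ and pairs $i,j\in G$ with $X_i^\top w\le X_j^\top w$, define
$$
\lambda_{ij}(a)=\frac{a_i^+}{|U_i|}+\frac{a_j^-}{|L_j|},\qquad D(a)=\sum_{i,j}\lambda_{ij}(a)(Y_i-Y_j),
$$
where $a^\pm$ are the positive and negative parts. Put $a_S=\Pi_S(Y_i-t_G)_{i\in G}$. Let $T(w)$ be the maximum of zero and the ratios $D(a_S)/\|a_S\|$, over all groups and layers with $a_S\ne0$.

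A large $T(w)$ indicates that $w$ orders some matched pairs incorrectly. We use these pairs to shrink an ellipsoid $E=\{v:(v-w)^\top\Sigma^{-1}(v-w)\le1\}$ of candidate directions. Write $\|x\|_\Sigma=(x^\top\Sigma x)^{1/2}$.

From the $LDL^\top$ factorization of $\Sigma$, obtain a rational square matrix $F$ with $\Sigma/4\preceq FF^\top\preceq\Sigma$. Let $b_1,\dots,b_{2d}$ be the columns of $\pm F/(d+1)$, and put $x_{ij}=X_j-X_i$. Assign a pair to class $0$ if $x_{ij}=0$, and otherwise to the first class $l$ that maximizes $x_{ij}^\top b_l$. For the vector $a$ attaining $T(w)$, let $D_l$ be the contribution of class $l$ to $D(a)$. Choose $l\ge1$ with the largest $D_l$, and set
$$
\zeta=\sum_{(i,j)\text{ in class }l}\lambda_{ij}(a)(Y_i-Y_j)\frac{x_{ij}}{x_{ij}^\top(w+b_l)}. \tag{3}
$$

We pass $\zeta$ to the shallow-cut ellipsoid method (Grötschel et al., 1988, Section 3.3), started from the ball of radius 2. Given any rational $\zeta\ne0$, this method returns an ellipsoid containing
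$$
\{v\in E:\zeta^\top(v-w)\le\|\zeta\|_\Sigma/(d+1)\}. \tag{4}
$$
Its ellipsoids have descriptions of polynomial length, and their volume falls below $(nd)^{-d}$ after polynomially many steps. We stop at that point, or earlier if $T(w)=0$ or $\zeta=0$. Let $\tilde\beta$ be the visited center with the smallest $T(w)$.

**Theorem 4.** Under Assumptions 1 and 2, $\tilde\beta$ is computable in polynomial time and
$$
\mathbb E\,\Delta(\tilde\beta)\le Cd^4(\log n)^{1/2}n^{-1/3}.
$$

**Remark 2.** Several ingredients of this procedure have precedents. The weighting follows Cohen et al. (2015) and plays the role of outlier removal in Blum et al. (1998). Kalai (2004) detected the variation of a monotone index function through its covariance with linear functions. Division by the margin, as in (3), was used for noisy halfspaces by Chen et al. (2020) and Chandrasekaran et al. (2025).

## 4 An application

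Consider linear classification with random label noise. Here $\|X\|\le1$, $\|\beta\|\le1$, $|X^\top\beta|\ge\gamma$, and $Y$ equals $1(X^\top\beta>0)$ flipped independently with a fixed rational probability $p\in(0,1/2)$.

Up to logarithms, $\gamma^{-2}\epsilon^{-1}$ observations suffice for error $\epsilon$, whereas the known efficient algorithms use $\gamma^{-2}\epsilon^{-2}$. Diakonikolas et al. (2023) showed that efficient statistical query algorithms need the quadratic dependence on $1/\epsilon$. Our reduction gives this exponent for all polynomial-time algorithms.

**Theorem 5.** Suppose that Assumption 3 holds, and fix $C_0,\kappa,\varepsilon>0$. No classifier $\hat Y$ computable in time polynomial in $1/\gamma$ and the length of the data satisfies
$$
\mathbb E\,P\{\hat Y(X)\ne1(X^\top\beta>0)\}\le C_0(d/\gamma)^\kappa n^{-1/2-\varepsilon}
$$
for all $n$ and all such distributions.

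## 5 Discussion

The groups formed by an isotonic fit remove the unknown link from the comparison of two directions. As a result, near root-$n$ estimation of the index in the loss (1) requires only monotonicity and bounded responses. Conditions on the covariates, or a lower bound on the slope of the link, are often introduced for statistical convenience. Theorems 1 and 3 show that, under LWE, some further condition is needed for computational reasons.

Our lower bounds are worst-case statements. They use discrete covariates, links whose derivative vanishes in places, and sample sizes that are large powers of $d$. They do not conflict with classical asymptotics in a fixed dimension. We have not determined the optimal powers of $d$ for polynomial-time estimators, or whether the exponent in Theorem 3 is attained when $s>1$.

## Supplementary material

### S1 Preliminaries

Write $f_i=f(X_i)$ and $\xi_i=Y_i-f_i$. Given the covariates, the $\xi_i$ are independent and centered, and each lies in an interval of length one.

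Any $N$ linear forms on $\mathbb R^r$ take at most $(2N+1)^r$ sign patterns. Hence directions in $\mathbb R^d$ induce at most $n^{2d}$ orderings of the sample, ties included.

Let $\mathcal H$ consist of intersections of two sets, each an open or closed halfspace, $\emptyset$, or $\mathbb R^d$. This class has VC dimension $O(d)$. By van der Vaart and Wellner (1996, Theorems 2.6.4 and 2.14.1),
$$
\epsilon_n=\sup_{H\in\mathcal H}\{|(\mathbb P_n-P)1_H|+|\mathbb P_n\xi1_H|\}\quad\text{satisfies}\quad\mathbb E\epsilon_n\le C(d/n)^{1/2}.
$$
Let $g(x)=u(x^\top w)$ with $u$ nondecreasing. Writing $g$, $\min(g,f)$, $g^2$ and $gf$ as integrals of indicators of level sets gives, uniformly in $u$ and $w$,
$$
|\mathbb P_n\xi g|\le6\epsilon_n\ \text{ if }|u|\le2,\qquad
\big|(\mathbb P_n-P)|g-f|^j\big|\le4\epsilon_n\ \text{ if }0\le u\le1,\ j=1,2. \tag{5}
$$
In particular, $\Delta(w)\le\Delta_n(w)+4\epsilon_n$ for all $w$.

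### S2 Proofs of Lemma 1 and Theorem 1

*Lemma 1.* The subgradient condition for $m$ gives $a\in[-1,1]^n$ with the stated signs and $a^\top(u-m)\le0$ for all $u\in\mathcal M_w$. Fix one choice of $(m,a)$ for each pair of orderings. Because $m$ takes finitely many values, $m\pm t\psi(m)\in\mathcal M_w$ for small $t>0$, so $a^\top\psi(m)=0$. Because $m+u\in\mathcal M_w$, we also have $a^\top u\le0$. This proves part 1.

For any $v$ and any $u\in\mathcal M_w$,
$$
\sum_ia_if_i\le\sum_ia_i(f_i-u_i)\le\sum_i|f_i-u_i|,
$$
which gives the inequality in part 2. If $v=\beta$, then $f_i=\psi(R_i)$ for a nondecreasing function $\psi$ on $\mathbb R$. By part 1,
$$
\sum_ia_if_i=\sum_ia_i\{\psi(R_i)-\psi(m_i)\}=\sum_i|f_i-\psi(m_i)|\ge n\Delta_n(w),
$$
since $\psi(m)\in\mathcal M_w$. ∎

*Theorem 1, part 1.* By Lemma 1,
$$
\sup_w|\hat\Delta(w)-\Delta_n(w)|\le\Xi:=\max_{w,v}|n^{-1}a(w,v)^\top\xi|.
$$
Given the covariates, the maximum involves at most $n^{4d}$ fixed vectors. Hoeffding's inequality gives $\mathrm{pr}(\Xi>t)\le2n^{4d}e^{-2nt^2}$, which proves Remark 1 and $\mathbb E\Xi\le C(d\log n/n)^{1/2}$. Since $\hat\Delta(\hat\beta)\le\hat\Delta(\beta)\le\Xi$, we obtain $\Delta(\hat\beta)\le2\Xi+4\epsilon_n$.

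*Part 2.* We first record a simple fact. If $f(x)>f(x')$ but $g(x)\le g(x')$, then every nondecreasing $u$ satisfies
$$
|u\{g(x)\}-f(x)|+|u\{g(x')\}-f(x')|\ge f(x)-f(x'). \tag{6}
$$
Let $X$ be uniform on the $2d$ signed coordinate vectors and $Y$ binary. Take $\pi(t)=(1+t)/2$ on $[-1,1]$, and draw $\beta$ uniformly from $\{\pm2\delta\}^d$ with $\delta=(d/n)^{1/2}/8$.

Changing one sign of $\beta$ changes the sample law by Kullback–Leibler divergence at most $(n/d)\,4\delta^2/(1/4-\delta^2)\le4/15$, and hence by total variation less than $1/2$. Thus $\hat g$ fails to order each pair of opposite points correctly with probability at least $1/4$. By (6), each failure adds at least $\delta/d$ to $\Delta(\hat g)$. The Bayes risk is therefore at least $\delta/4$. Finally, $\|\beta\|\le1$ when $n\ge d^2$. ∎

### S3 Proof of Theorem 2, part 1

Redefine $\pi$ outside $[-1,1]$ by continuing it with slope one. It then has a nondecreasing right inverse $\psi:[0,1]\to[-2,2]$. Put $\zeta_t=\mathbb P_n[(Y-\hat f_{w_t})X]$ and $e_t=\mathbb P_n(\hat f_{w_t}-f)^2$. By (2), $\zeta_t^\top w_t\le0$ and
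$$
\zeta_t^\top\beta=\mathbb P_n\big[(Y-\hat f_{w_t})\{X^\top\beta-\psi(\hat f_{w_t})\}\big]\ge e_t-12\epsilon_n .
$$
Here we used (5) and $\{\pi(z)-\pi(z')\}(z-z')\ge\{\pi(z)-\pi(z')\}^2$. As $\|\zeta_t\|\le1$,
$$
\|w_{t+1}-\beta\|^2\le\|w_t-\beta\|^2-2N^{-1}(e_t-12\epsilon_n)+N^{-2}.
$$
Summing over $t$ gives $\min_te_t\le12\epsilon_n+1/N$.

The mean squared residual equals $e_t-2\mathbb P_n\xi\hat f_{w_t}$ plus a term free of $t$. Both parts of (5) now give $P(\tilde f-f)^2\le C\epsilon_n+1/N$. Fitted values are averages of responses, so all iterates have polynomial length. ∎

### S4 Proof of Lemma 2

*Construction.* If $B=1$, add to the last coordinate of $c$ an integer drawn uniformly from $[5k^2,q-5k^2]$. If $B=0$, leave $c$ unchanged. Represent the result, again called $c$, by integers in $(-q/2,q/2)$.

Let $W$ be $c$ plus a uniform vector on $[-1/2,1/2]^k$. Let $\rho$ be the smallest of the numbers $(q/2)(1-1/k)^j$, $j\ge0$, that is at least $\|W\|_\infty$. Put $W'=\rho W/\|W\|_\infty$, and round $W'$ to the nearest integer vector $W''$. With $\tau=(-\sigma^\top,1)^\top$, define
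$$
Z=\frac{(1,\mathrm{vec}(W''W''^\top))}{2kq^2},\qquad
\theta=\frac{(-6k^4,\mathrm{vec}(\tau\tau^\top))}{7k^4}.
$$
Since $\|W''\|_\infty\le q$ and $\|\tau\|_1\le k^2$, both vectors have norm at most one.

The value of $W''$ is determined by the position of $W$ relative to polynomially many hyperplanes, because $W''=0$ whenever $\rho<1/2$. Drawing the uniform vector to $k$ binary digits therefore changes $W''$ with exponentially small probability. We ignore such simulation errors below. Part 1 holds because a shifted uniform element of $\mathbb Z_q^k$ is uniform.

*Margin.* Both $|\tau^\top(W-c)|$ and $|\tau^\top(W''-W')|$ are at most $k^2/2$, and $W=uW'$ with $1-1/k<u\le1$. If $B=0$, then $\tau^\top c=e+jq$ for an integer $j$. There are three cases.

- If $B=0$ and $j=0$, then $|\tau^\top W''|\le2k^2$.
- If $B=0$ and $j\ne0$, then $|\tau^\top W'|\ge q/2$, and so $|\tau^\top W''|\ge3k^2$.
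- If $B=1$, then $|\tau^\top c|\ge5k^2-k$, and so $|\tau^\top W''|\ge3k^2$.

Thus $Z^\top\theta\le-\gamma$ in the first case and $Z^\top\theta\ge\gamma$ in the others.

*Probability of the first case.* We have $j=0$ whenever $|\sum_{i<k}\sigma_iW_i|\le q/4$. The variables $W_i$, $i<k$, are independent and uniform on $[-q/2,q/2]$. The sum is therefore symmetric, unimodal, and bounded by $k^2q/2$. Hence the event has probability at least $1/(2k^2)$.

*Domination.* Let $\mu$ be the uniform law on $[-q/2,q/2]^k$. When $B=0$, the density of $W$ with respect to $\mu$ is at most $q$. When $B=1$, it is at least one on
$$
\Omega=\{W:\mathrm{dist}(\tau^\top W,q\mathbb Z)\ge6k^2\}.
$$
Indeed, for a unit cell meeting $\Omega$ and any value of $e$, exactly one admissible shift produces the last coordinate of that cell.

Under $\mu$ and given $W'$, the factor $u$ has density proportional to $u^{k-1}$ on $(1-1/k,1]$, which is at most $3k$. Suppose that $L=|\tau^\top W'|\ge q/2$. Then $uL$ ranges over an interval of length $L/k$, and
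$$
\mu(\Omega^c\mid W')\le\frac{3k}{L}\Big(\frac{L}{kq}+2\Big)12k^2\le\frac{180}{k}\le\frac12 .
$$
For every event $\mathcal E$ determined by $W'$ and contained in $\{L\ge q/2\}$, it follows that
$$
P_0(\mathcal E)\le q\,\mu(\mathcal E)\le2q\,\mu(\mathcal E\cap\Omega)\le2qP_1(\mathcal E).
$$
For $z^\top\theta>0$, take $\mathcal E=\{Z=z,\ L\ge q/2\}$. By the cases above, $P_0(\mathcal E)=P_0(z)$. ∎

We shall use the following consequence. Let $A(z)=1(z^\top\theta<0)$, and suppose that $\mathrm{pr}(B=0)=\alpha\le1/2$. For LWE samples, $\eta(z)=\mathrm{pr}(B=0\mid Z=z,\sigma)$ satisfies
$$
\eta(z)=1\ \text{ if }A(z)=1,\qquad \eta(z)\le4q\alpha\ \text{ if }A(z)=0. \tag{7}
$$

### S5 Proofs of Theorem 2, part 2, and Theorem 5

Suppose that the estimator in question exists. Let $n=k^{2J}$ for a large fixed integer $J$, and let $\alpha=1/(kqn^{1/2})$. Draw independent bits with $\mathrm{pr}(B_i=0)=\alpha$. Let $X_i$ encode $B_i$ using a fresh input sample, and draw $Y_i\sim\mathrm{Bernoulli}(p_{B_i})$.

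For Theorem 5, take $(p_0,p_1)=(p,1-p)$. For Theorem 2, take $(p_0,p_1)=(1/2-c_s\gamma^s,1/2)$, where $c_s>0$ is a small rational constant.

Assume that the input consists of LWE samples. Define an *ideal experiment* with the same covariates, in which the response has mean $p_0$ if $A(X)=1$ and $p_1$ otherwise. By (7), the Kullback–Leibler divergence of the simulated experiment from the ideal one is at most
$$
\frac{n(4q\alpha)^2}{p_1(1-p_1)}=O(k^{-2}).
$$
Given $\sigma$, the ideal experiment belongs to the model of the theorem, with $\beta=\theta$. For Theorem 2, the link rises smoothly from $p_0$ to $p_1$ over $[-\gamma,\gamma]$.

The estimator yields a prediction $\hat A$ of $A$. For Theorem 5, take $\hat A=1-\hat Y$. For Theorem 2, take $\hat A=1\{\hat f<(p_0+p_1)/2\}$, so that $P(\hat A\ne A)\le4P(\hat f-f)^2/(p_1-p_0)^2$. In both cases, the ideal experiment has $\mathbb EP(\hat A\ne A)=O(k^{\kappa'}n^{-1/2-\varepsilon})$, with $\kappa'$ independent of $J$. The covariate law is $\alpha P_0+(1-\alpha)P_1$, so for large $J$,
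$$
\mathbb E\{P_0(\hat A\ne A)+P_1(\hat A\ne A)\}=O(k^{\kappa'+5}n^{-\varepsilon})=O(k^{-4}).
$$
By the inequalities of Markov and Pinsker, with probability tending to one in the simulated experiment,
$$
P_0(\hat A=1)-P_1(\hat A=1)\ge(2k^2)^{-1}-k^{-3}.
$$
For uniform input, the corresponding difference is zero. Estimate it from $k^5$ fresh encodings of each bit, and compare the estimate with $1/(4k^2)$. By Chebyshev's inequality, this polynomial-time test has vanishing error probabilities, contrary to Assumption 3. ∎

### S6 Proof of Theorem 3

Suppose that $\hat g$ exists. Fix an integer $J\ge2$ with $J\varepsilon\ge2\kappa+9s+7$. For a small rational $c_s\in(0,1)$, put
$$
n=k^J,\quad d=k^2+2,\quad K=\lceil n^{1/(2s+1)}\rceil,\quad \delta=c_s(\gamma/K)^s,\quad \alpha=2^{-J}/(4q).
$$
Implicit constants below do not depend on $k$.

*Step 1: matching moments.* Put mass $2^{-J}\binom{J+1}{i}$ at $\omega^{(i)}=(2i-1)/(2J+1)$, for $0\le i\le J+1$. The even and odd values of $i$ give probability measures $\nu_{\rm e}$ and $\nu_{\rm o}$. A finite difference of order $J+1$ annihilates polynomials of degree at most $J$, so these measures have the same first $J$ moments.

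Only $\omega^{(0)}$ is negative. Hence $\nu_{\rm o}$ is supported on $(0,1]$, and $\nu_{\rm e}$ is a mixture of the point $\omega^{(0)}$, with weight $2^{-J}$, and a law $\nu_+$ on $(0,1]$.

*Step 2: the simulated experiment.* For $1\le l\le K$, draw independent bits with $\mathrm{pr}(B_l=0)=\alpha$, and encode them as $Z_l$. Set $\omega_l=\omega^{(0)}$ if $B_l=0$, and draw $\omega_l\sim\nu_+$ otherwise. Define
$$
x_{l0}=\tfrac12(l/K,0),\qquad x_{l1}=\tfrac12(l/K,Z_l),\qquad p_l=\tfrac14+2\delta l\in[\tfrac14,\tfrac12].
$$
Draw $n$ covariates uniformly from these $2K$ points. Draw binary responses with mean $p_l$ at $x_{l0}$ and $p_l+\delta\omega_l$ at $x_{l1}$. Run the estimator, and compute
$$
\hat A_l=1\{\hat g(x_{l1})<\hat g(x_{l0})\},\qquad
\Psi=\frac1K\sum_{l=1}^K\hat A_l\{1(B_l=0)-\alpha\}.
$$
All of this takes polynomial time and does not use $\sigma$.

*Step 3: a total variation bound.* Consider $N$ responses with mean $p_l+\delta\omega$. Their likelihood ratio against $\omega=0$ is
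$$
\prod_{i=1}^N\Big[1+\frac{\delta\omega}{\{p_l(1-p_l)\}^{1/2}}\,Y_i^*\Big],\qquad Y_i^*=\frac{Y_i-p_l}{\{p_l(1-p_l)\}^{1/2}}.
$$
Products of distinct $Y_i^*$ are orthonormal under $\omega=0$, and $p_l(1-p_l)\ge1/6$. Suppose that two laws for $\omega$ on $[-1,1]$ share their first $r\ge0$ moments. Expanding the product and applying the Cauchy–Schwarz inequality bounds the total variation distance of the two mixtures by
$$
\Big\{\sum_{j>r}\binom Nj(6\delta^2)^j\Big\}^{1/2}.
$$
The number $N$ of observations at $x_{l1}$ satisfies $\mathbb E\binom Nj\le\{n/(2K)\}^j$, and $n\delta^2/K\le\gamma^2$. By Jensen's inequality, the expected distance is at most
$$
\Big\{\sum_{j>r}(3\gamma^2)^j\Big\}^{1/2}\le(3\gamma)^{r+1}\le k^{-9(r+1)}. \tag{8}
$$

*Step 4: uniform input.* In this case, $B_l$ affects the data only through the responses at $x_{l1}$. Applying (8) with $r=0$,
$$
|\mathbb E\Psi|\le\alpha\max_l\big|\mathrm{pr}(\hat A_l=1\mid B_l=0)-\mathrm{pr}(\hat A_l=1\mid B_l=1)\big|\le k^{-9}.
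$$

*Step 5: LWE input is close to a monotone model.* Condition on $\sigma$ and all the $Z_l$, and write $A_l=A(Z_l)$. The $\omega_l$ remain independent. By (7), $\omega_l=\omega^{(0)}$ if $A_l=1$. If $A_l=0$, the law of $\omega_l$ is
$$
t_l\nu_{\rm e}+(1-t_l)\nu_+,\qquad t_l=2^J\eta(Z_l)\le1 .
$$
Define an ideal experiment by replacing $\nu_{\rm e}$ with $\nu_{\rm o}$ in this mixture. By (8) with $r=J$, the joint law of $\sigma$, the $Z_l$ and the data changes in total variation by at most $Kk^{-9(J+1)}\le k^{-9}$.

In the ideal experiment, $\omega_l$ has the sign of $Z_l^\top\theta$ for every $l$. Take $\beta=\frac12(1,\theta/(3K))$. Then
$$
x_{l0}^\top\beta=\frac{l}{4K},\qquad x_{l1}^\top\beta=\frac{l}{4K}+\frac{Z_l^\top\theta}{12K}.
$$
These $2K$ index values are separated by at least $\gamma/(12K)$. In their increasing order, the response means are nondecreasing, with increments at most $2\delta$.

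Join successive means by rescaled copies of a fixed smooth nondecreasing function that is constant near both endpoints, and extend the result by constants. This link has derivatives of orders $1,\dots,s$ bounded by a multiple of $\delta(12K/\gamma)^s$ that depends only on $s$. For small $c_s$, the ideal data, given $\sigma$ and all $(Z_l,\omega_l)$, are therefore a random sample from a member of $\mathcal P_s(d)$.

*Step 6: conclusion.* Since $|\omega_l|\ge1/(2J+1)$, inequality (6) gives, in the ideal experiment,
$$
\Delta(\hat g)\ge\frac{\delta}{2(2J+1)}\cdot\frac1K\sum_l1(\hat A_l\ne A_l).
$$
Now $1/\delta=O(k^{9s}n^{s/(2s+1)})$. The assumed risk bound shows that the expected proportion of mistakes is $O(k^{2\kappa+9s}n^{-\varepsilon})=O(k^{-7})$. By Step 5, the same holds in the simulated experiment.

In that experiment, $A_l=1$ implies $B_l=0$. Hence
$$
\hat A_l\{1(B_l=0)-\alpha\}\ge(1-\alpha)A_l-1(\hat A_l\ne A_l).
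$$
By Lemma 2, $\mathbb EA_l\ge\alpha/(2k^2)$. Thus $\mathbb E\Psi\ge\alpha/(4k^2)-O(k^{-7})$, which exceeds a positive multiple of $k^{-6}$ for large $k$.

Declare the input to be LWE with probability $(1+\Psi)/2$. By Step 4, this test has inverse-polynomial advantage, contrary to Assumption 3. ∎

### S7 Proof of Theorem 4

We may assume that $d\le n$. Condition on the covariates.

*Step 1: the layers.* Since $\ell_i\le4n\phi_i^2$, each weight is halved $O(\log n)$ times. Halving a weight decreases $\Gamma$. It therefore divides that observation's $\ell_i$ by at most four and decreases no other $\ell_j$. Every altered observation ends with $\ell_i>2(d+1)/|S|$, while $\sum_i\ell_i\le d+1$. Thus each layer is less than half as large as the preceding one.

All operations are rational if the ratios defining $T(w)$ are compared through their signs and squares. The procedure therefore runs in polynomial time.

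*Step 2: a uniform bound for the noise.* Put $M=2d^{1/2}(d+1)$. For every $x$,
$$
\|x\|_\Sigma/M\le\max_lx^\top b_l\le\|x\|_\Sigma/(d+1). \tag{9}
$$
For $v\in E$ and a pair in class $l\ge1$, the denominator in (3) is therefore positive, and
$$
|x_{ij}^\top v|\le x_{ij}^\top w+\|x_{ij}\|_\Sigma\le Mx_{ij}^\top(w+b_l).
$$
Define $r_{ij}=x_{ij}^\top v/\{Mx_{ij}^\top(w+b_l)\}\in[-1,1]$ on class $l\ge1$, and $r_{ij}=1$ on class $0$. We claim that, with probability at least $1-1/n$ and for $\nu=Cd(\log n)^{1/2}\ge1$,
$$
\Big|\sum_{\text{class }l}\lambda_{ij}(a)r_{ij}(\xi_i-\xi_j)\Big|\le\nu\|a\|,\qquad\|\Pi_S\xi\|\le\nu. \tag{10}
$$
This holds simultaneously for all ellipsoids, all $v\in E$, all intervals $G$ of the ordering by $w$, all layers $S$ of $G$, all $a\in V_S$, and all $l$.

To prove the claim, consider the matrix with entries $1(j\in U_i)/|U_i|$. If $i$ is $r$th from the top of $G$, then $|U_i|\ge r$. Applied to a vector, row $i$ is thus bounded in absolute value by the mean of the $r$ largest absolute coordinates. By Hardy's inequality, the matrix has operator norm at most 2. The same holds for the sets $L_j$. The sum in (10) is consequently a linear form in $\xi$ whose coefficient vector has norm at most $3\|a^+\|+3\|a^-\|\le5\|a\|$.

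The ordering, the classes and the integers $\lfloor nr_{ij}\rfloor$ are determined by the signs of at most $n^C$ linear forms in $(w,v,b_1,\dots,b_{2d})$. These forms are
$$
x_{ij}^\top w,\qquad x_{ij}^\top(b_l-b_{l'}),\qquad x_{ij}^\top\{v-(tM/n)(w+b_l)\}\quad(t=-n,\dots,n).
$$
They have at most $\exp(Cd^2\log n)$ sign patterns. Each ordering has at most $n^2$ intervals, and the layers of an interval do not depend on the responses. The unit sphere of each $V_S$ has a $1/n$-net with at most $(3n)^{d+1}$ points.

We have $\sum\lambda_{ij}(a)=\|a\|_1$ and $\sum|\lambda_{ij}(a)-\lambda_{ij}(a')|\le\|a-a'\|_1$. For a unit vector $a$, rounding $r_{ij}$ and moving to the net thus change the sum by at most $4n^{-1/2}$. Hoeffding's inequality and a union bound prove the first part of (10). The same nets give the second. Assume (10) from now on.

*Step 3: some center has a small diagnostic.* Let $\Lambda=\nu+2dM(\nu+2)$, and suppose that $T(w)>\Lambda$. By (10), $D_0\le\nu\|a\|$, so the selected class satisfies
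$$
\zeta^\top(w+b_l)=D_l>M(\nu+2)\|a\|.
$$
In particular, $\zeta\ne0$.

Take $v\in E$ with $\|v-\beta\|\le1/n$. If $(f_i-f_j)r_{ij}>0$, then $x_{ij}^\top\beta$ and $x_{ij}^\top v$ have opposite signs. In that case, $|f_i-f_j|\le|x_{ij}^\top(\beta-v)|\le2/n$. Hence
$$
\zeta^\top v=M\sum_{\text{class }l}\lambda_{ij}(a)r_{ij}(Y_i-Y_j)\le M(\nu+2)\|a\|<\zeta^\top(w+b_l).
$$
By (9), $v$ belongs to the set (4).

If every visited center had $T(w)>\Lambda$, the procedure would not stop early, and all its ellipsoids would contain the ball of radius $1/n$ about $\beta$. That ball has volume greater than $(nd)^{-d}$, a contradiction. Therefore $T(\tilde\beta)\le\Lambda$.

*Step 4: a small diagnostic bounds the projections.* Fix $w$, a group $G$ and a layer $S$. By (2), the residuals sum to zero over each group, and to at most zero over $\{j:X_j^\top w\ge X_i^\top w\}$. The mean response on $U_i$ is thus at most $t_G+h$. Similarly, the mean on $L_j$ is at least $t_G$. It follows that
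$$
D(a_S)\ge a_S^\top(Y-t_G)-h\|a_S\|_1\ge\|a_S\|^2-h|S|^{1/2}\|a_S\|.
$$
Together with (10), this gives
$$
N_S:=\|\Pi_S(f_i-t_G)_{i\in G}\|\le T(w)+\nu+h|S|^{1/2}. \tag{11}
$$

*Step 5: the projections bound the error.* Let $z_i=X_i^\top\beta$, and let $\bar z$ be the $\phi$-weighted mean of $z_i$ on $S$. Put
$$
u_i=\phi_i(z_i-\bar z),\qquad Q_S=\sum_{i\in S}\phi_i|f_i-\pi(\bar z)|.
$$
Then $u\in V_S$ and $\sum_iu_i=0$. If $\|u\|^2\le1/n$, the Lipschitz condition gives $Q_S\le\|u\|_1\le1$.

Otherwise, the Cauchy–Schwarz inequality for $\Gamma$ gives $u_i^2\le\ell_i(\|u\|^2+1/n)\le2\ell_i\|u\|^2$. Combining this with $\|u\|^2\le\|u\|_\infty\|u\|_1$ yields
$$
\|u\|\le4\{(d+1)/|S|\}^{1/2}\|u\|_1.
$$
The positive parts of $\pi(z)-\pi(\bar z)$ and $z-\bar z$ are both nondecreasing in $z$, and their negative parts are both nonincreasing. Apply Chebyshev's association inequality with weights $\phi_i$ to each pair. Since $\sum_iu_i^+=\sum_iu_i^-=\|u\|_1/2$, we obtain
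$$
\frac{Q_S\|u\|_1}{2|S|}\le\sum_{i\in S}\{f_i-\pi(\bar z)\}u_i=\sum_{i\in S}(f_i-t_G)u_i\le N_S\|u\|.
$$
In both cases, $Q_S\le1+8\{(d+1)|S|\}^{1/2}N_S$. Because $(\phi_i)\in V_S$,
$$
\sum_{i\in S}\phi_i|f_i-t_G|\le2Q_S+\Big|\sum_{i\in S}\phi_i(f_i-t_G)\Big|\le2+17\{(d+1)|S|\}^{1/2}N_S.
$$

Every member of $G$ has weight one in some layer, and the layer sizes decrease geometrically. Summing over layers and using (11),
$$
\sum_{i\in G}|f_i-\hat f_w(X_i)|\le Cd^{1/2}\big[\{T(w)+\nu\}|G|^{1/2}+h|G|\big].
$$
There are at most $1/h$ groups, so
$$
\Delta_n(w)\le Cd^{1/2}\big[\{T(w)+\nu\}(nh)^{-1/2}+h\big].
$$
Take $w=\tilde\beta$ and use $\Lambda\le Cd^{7/2}(\log n)^{1/2}$. The theorem follows from (5), since the exceptional event contributes at most $1/n$ to the risk. ∎
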